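\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\setlist{leftmargin=*}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{ass}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\brho}{\boldsymbol{\rho}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

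\title[Hairer--Quastel universality for rough nonlinearities]{Hairer--Quastel universality for rough nonlinearities via the maximum principle and Gaussian integration by parts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hairer--Quastel growth model on the torus converges to the KPZ equation for every locally Lipschitz nonlinearity whose derivative grows like $\exp(o(x^2))$, and in particular for $\bF(x)=|x|$. This confirms a prediction of Hairer and Xu. Earlier results for this model need more than two derivatives, while earlier results for Lipschitz nonlinearities modify the equation so that it has a Gaussian invariant measure. Our proof also covers H\"older exponents slightly below one. It needs no symmetry, allows arbitrary continuous initial data, and gives a polynomial rate for Lipschitz data. For uniformly Lipschitz nonlinearities it applies on the whole line.
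\end{abstract}
\maketitle

\section{Introduction}
Kardar, Parisi and Zhang \cite{KPZ} proposed that a randomly growing one-dimensional interface is described by
\begin{align}
\partial_t\bh=\Delta\bh+\beta|\grad\bh|^2+\xi. \label{KPZ}
\end{align}
Here $\xi$ is a space-time white noise of unit intensity on $\R\times\X$, and $\X$ is either $\T=\R/\mathbb{Z}$ or $\R$. By the solution of \eqref{KPZ} we mean the \emph{Cole--Hopf solution} $\bh=\beta^{-1}\log\mathbf{z}$, where $\partial_t\mathbf{z}=\Delta\mathbf{z}+\beta\mathbf{z}\xi$ in the It\^o sense \cite{BG}. If $\beta=0$, we mean the solution of the linear equation. \emph{Weak universality} asserts that the quadratic term in \eqref{KPZ} emerges from an essentially arbitrary dependence of the growth rate on the slope. Hairer and Quastel \cite{HQ} formulated this through the model
\begin{align}
\partial_t\bh^\e=\Delta\bh^\e+\e^{-1}\bF(\e^{1/2}\grad\bh^\e)+\brho_\e*\xi, \label{HQ}
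\end{align}
in which $\brho_\e$ smooths the noise at parabolic scale $\e$.

There have been two approaches to \eqref{HQ}. The first uses regularity structures. On the torus, for even $\bF$ and suitable H\"older initial data, convergence was proved for polynomials in \cite{HQ}, for $\bF\in\mathcal{C}^{7+}$ by Hairer and Xu \cite{HX}, and for $\bF\in\mathcal{C}^{2+}$ by Kong and Zhao \cite{KZ}; see \cite{KWX} for other smoothing mechanisms and Poisson noise. These proofs expand $\bF$ to second order, so they stop at two derivatives. Hairer and Xu suggested in \cite[Section 1.3]{HX} that any Lipschitz $\bF$ of moderate growth should be allowed, and they singled out $\bF(x)=|x|$.

The second approach uses energy solutions. Gubinelli and Perkowski \cite{GP16} treat Lipschitz $\bF$ at stationarity, after placing a Fourier projection $\Pi_N$ in front of both the noise and the nonlinearity. The projection makes the invariant measure Gaussian. Yang \cite{Y23} reaches continuous initial data by adding to such a projected solution $\bh^{N,1}$ a remainder controlled by the maximum principle. The sum solves \eqref{HQ} with the additional term $-\e^{-1}(1-\Pi_N)\bF(\e^{1/2}\grad\bh^{N,1})$, and its gradient converges in law as a distribution. On the line, \cite{Y25} derives \eqref{KPZ} from lattice models with polynomial nonlinearities and explicit invariant measures.

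In this paper we treat \eqref{HQ} itself, with no projection and no invariant measure, at and slightly below Lipschitz regularity.

\subsection{Universality}
We first say what a solution is, and then list our assumptions.

\begin{definition}
Let $\mathbf{X}^\e$ solve \eqref{HQ} with $\bF=0$ and zero initial data. A \emph{solution} of \eqref{HQ} is a continuous function $\bh^\e$ such that $w=\bh^\e-\mathbf{X}^\e$ is a viscosity solution of $\partial_tw=\Delta w+\e^{-1}\bF(\e^{1/2}\grad w+\e^{1/2}\grad\mathbf{X}^\e)$. On $\R$ we also require at most linear growth, locally uniformly in time.
\end{definition}

This includes classical solutions. If $\bF$ is uniformly Lipschitz, there is exactly one solution. For other $\bF$, our results apply to every solution.

\begin{ass}\label{a:noise}
The kernel $\brho_\e$ is the mass-preserving parabolic rescaling of $\brho=\brho_t(x)\,\nu(\mathrm{d}t)\,\mathrm{d}x$, and one of the following holds.
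\begin{enumerate}[label=(\alph*)]
\item The measure $\nu$ is Lebesgue measure on $[0,1]$ or the point mass at $0$. The function $\brho_t(x)$ is smooth and vanishes for $|x|\geq1$, and $\brho$ has total mass one.
\item We have $\X=\T$, $\nu$ is the point mass at $0$, and $\widehat\brho_0$ is the indicator function of a bounded symmetric interval of positive length.
\end{enumerate}
\end{ass}

\begin{ass}\label{a:F}
For some $\alpha\in(\alpha_0,1]$, where $\alpha_0<1$ is a universal constant, $\bF$ is locally $\alpha$-H\"older and $\|\bF\|_{\mathcal{C}^\alpha[-r,r]}\leq\exp(o(r^2))$ as $r\to\infty$. If $\X=\R$, then $\bF$ is uniformly Lipschitz.
\end{ass}

\begin{ass}\label{a:data}
The data $\bh^\e(0,\cdot)$ are deterministic and converge locally uniformly to a continuous function $\bh_0$. If $\X=\R$, then $|\bh^\e(0,x)|\leq C(1+|x|)$ uniformly in $\e$.
\end{ass}

Let us comment on these. Up to a rescaling and a shift in time, case (a) contains the noises of \cite{HQ,HX,KZ}. Case (b) is the Fourier cutoff $\Pi_N\xi$ of \cite{GP16,Y23}. In Assumption \ref{a:F}, $\alpha=1$ means locally Lipschitz. Random initial data independent of $\xi$ are covered by conditioning.

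Let $P_t$ be the heat kernel, and put $K(t,x)=K_t(x)=\grad P_t(x)\mathbf{1}_{t>0}$. Let $G$ be a centered Gaussian variable of variance $\sigma^2=\|K*\brho\|_{L^2(\R^2)}^2$, and define
\begin{align}
\mathbf{a}=\sigma^{-2}\E[G\,\bF(G)],\qquad \beta=\tfrac12\sigma^{-4}\E[(G^2-\sigma^2)\bF(G)].\label{beta}
\end{align}
For smooth $\bF$ these are $\E\bF'(G)$ and $\frac12\E\bF''(G)$. For $\bF(x)=|x|$ we get $\beta=(2\pi\sigma^2)^{-1/2}$.

\begin{theorem}\label{t1}
There is a universal $\alpha_0<1$ for which the following holds. Under Assumptions \ref{a:noise} and \ref{a:F}, there are constants $\mathbf{C}_\e$ and $\mathbf{v}_\e=\e^{-1/2}(\mathbf{a}+o(1))$, depending only on $\bF,\brho,\X,\e$, such that for all data as in Assumption \ref{a:data},
\begin{align}
\bh^\e(t,x-\mathbf{v}_\e t)-\mathbf{C}_\e t-\bh^{(\e)}(t,x)\ \longrightarrow\ 0 \label{main}
\end{align}
locally uniformly on $[0,\infty)\times\X$ in probability. Here $\bh^{(\e)}$ solves \eqref{KPZ} with $\beta$ from \eqref{beta}, initial data $\bh_0$, and the white noise $\xi(t,x-\mathbf{v}_\e t)$. If $\bF$ is even and $\brho$ is even in $x$, then $\mathbf{v}_\e=0$.
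\end{theorem}

The law of $\bh^{(\e)}$ does not depend on $\e$. Thus the recentered height converges in law to the KPZ equation, and its gradient converges to the stochastic Burgers equation. In the symmetric case the convergence is in probability.

\subsection{Rate of convergence}
We deduce Theorem \ref{t1} from a quantitative statement.

\begin{theorem}\label{t2}
There is a universal $c_*>0$ with the following property. In the setting of Theorem \ref{t1}, let $\bh^\e(0,\cdot)=\bh_0$ be Lipschitz, and fix $t_+,D>0$. For small $\e$, with probability at least $1-\e^D$, the left side of \eqref{main} is at most $\e^{c_*}$ in absolute value for all $t\leq t_+$ and $|x|\leq\e^{-1}$.
\end{theorem}

Our constants $1-\alpha_0$ and $c_*$ are very small. We do not know whether Theorem \ref{t1} holds for every continuous $\bF$ of moderate growth. For quadratic $\bF$, the sharp rate in a weak topology is found in \cite{GHS}. Also, our topology is the uniform one, whereas \cite{HQ,HX,KZ} obtain H\"older convergence.

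Let us describe the proof and its sources. As in \cite{Y23}, the maximum principle carries a comparison forward in time. We use it in the manner of monotone schemes \cite{BS}: it suffices to compare \eqref{HQ} with a quadratic model on a time interval of length $\e^\gamma$, with an error much smaller than $\e^\gamma$. On this interval we estimate only Malliavin derivatives of the difference, and we absorb its mean into $\mathbf{C}_\e$. This principle comes from the spectral gap approach to renormalization \cite{LOTT,HS}. Its possible use for weak universality is mentioned in \cite{KZ}, and Malliavin calculus is used for a related problem in \cite{FG}. We apply it to the solution itself. The linearized equation involves only $\bF'$, and we study it by Young estimates and a one-term expansion in the spirit of \cite{DD,GIP}. Two integrations by parts, one in the noise and one in space, let us average $\bF'$ without using its continuity.

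\subsection{Organization}
Section \ref{s2} deduces both theorems from the short-time comparison, which is proved in Section \ref{s3}. The appendices contain a deterministic estimate for linear equations, and standard facts on Gaussian fields and the stochastic heat equation.

\section{Proof of Theorems \ref{t1} and \ref{t2}}\label{s2}
The argument has three parts.
\begin{itemize}
\item We state the short-time comparison for a class of microscopic models (Proposition \ref{p:step}).
\item We place \eqref{HQ} and a quadratic model in this class, with matching velocities (Lemma \ref{l:models}).
\item We iterate the comparison using the maximum principle.
\end{itemize}

\subsection{Microscopic models}
Let $\mu>0$ be a small universal constant, fixed in Section \ref{s:lin}. Put $\lambda=\mu/100$ and $\gamma=\lambda/10$, let $\kappa>0$ be much smaller than $\gamma$, and set
\begin{align*}
\delta=\e^{1/2},\quad \Lambda=\e^{-\kappa},\quad \tau=\e^{\gamma},\quad T=\tau\e^{-2},\quad \ell=\e^{\lambda-1},\quad T_0=\e^{\mu-2},\quad R=\e^{-1/32}.
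\end{align*}
We work on $\Sp=\R/M\mathbb{Z}$, where $M=\e^{-1}$ or $M=\e^{-3}$, with a white noise on $\R\times\Sp$ again called $\xi$. We write $z=(t,x)$, $\la t\ra=1+|t|$ and $|z|_*=1+|t|^{1/2}+|x|$. The average over a set $I$ is $\Av_I$.

An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $D$, its probability is at least $1-\e^D$ for small $\e$. This is always uniform in points, times and admissible data. We write $A\lesssim B$ or $A=O(B)$ if $|A|\leq\Lambda^CB$ for small $\e$, w.o.p.\ if the quantities are random. A constant $C$ in an exponent is universal and does not depend on $\mu$ or $\kappa$. Thus $\lesssim$ absorbs constants and logarithms. We choose $\kappa$ so that $\Lambda^C\leq\tau^{-1/8}$ for the finitely many such $C$ that occur, and we take $\alpha_0=1-\kappa/6$.

We use two kernels. One is the sheared kernel $\rho_t(x)=\brho_t(x-\delta\mathbf{a}t)$. The other is a fixed kernel $\wt\rho$ of type (a) that is nonnegative, even, and concentrated at time $0$. The spatial Fourier transforms of both satisfy, for every $j$,
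\begin{align}
|\widehat\rho_t(\upsilon)|\leq C_j(1+|\upsilon|)^{-j},\qquad|\widehat\rho_t(\upsilon)-\widehat\rho_t(0)|\leq C|\upsilon|,\qquad\int\widehat\rho_t(0)\,\nu(\mathrm{d}t)=1.\label{rho}
\end{align}
In what follows $\rho$ may stand for either kernel, and a tilde marks objects attached to a second model. Let $k$ be the periodization of $K*\rho$, and let $\psi=k*\xi$, a stationary Gaussian field.

\begin{definition}
A \emph{model} is a pair $(F,\rho)$, where $F$ is smooth with compact support and $f=F'$ satisfies
\begin{align}
|F|+|f|\leq\Lambda,\qquad|f'|\leq\e^{-10},\qquad|\E f(\psi)|\leq\delta\tau^{-1/4},\qquad|\E f'(\psi)-2\beta|\leq\e^{1/4}.\label{model}
\end{align}
A smooth deterministic function $h_0$ on $\Sp$ is \emph{admissible} if $|\grad h_0|+|\grad^2h_0|\leq1$ and $|h_0(x)-h_0(x')|\leq\Lambda|x-x'|^{1/2}$ for $|x-x'|\leq\sqrt T$. We let $h$ solve
\begin{align}
\partial_th=\Delta h+\delta F(\grad h)+\rho*\xi,\qquad h(0)=h_0.\label{micro}
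\end{align}
\end{definition}

We need a local direction in which to differentiate. Fix a smooth nonzero $\chi_0\geq0$, even in $x$ and supported in $[-3,-2]\times[-1,1]$. Let $e(z)$ be the multiple of $\chi_0(z)k(-z)$ with $\int k(-z)e(z)\dd z=1$. The multiple is bounded, because on $[2,3]\times[-1,1]$ the function $k$ converges as $\e\to0$ to a nonzero function analytic in $x$. Put
\begin{gather*}
e_z=e(\cdot-z),\qquad N(z)=\xi(e_z),\\
K^R(z)=K(z)\mathbf{1}_{t\leq R^2},\qquad\check K^R(z)=K^R(-z),\qquad K^e(z)=K(z)(k*e)(-z).
\end{gather*}
Then $\D_{e_z}\psi(z)=\E[\psi(z)N(z)]=1$, where $\D$ is the Malliavin derivative. The kernel $K^e$ is supported in times $[0,3]$.

\begin{definition}
For two models $(F,\rho)$ and $(\wt F,\wt\rho)$, define
\begin{align*}
\mathfrak{c}&=\E f(\psi)+\delta\,\E\big[Nf(\psi)\,K^R*F(\psi)\big]-\delta\,\E\big[f(\psi)\,K^e*f(\psi)\big],\\
\mathfrak{v}&=\delta(\mathfrak{c}-\wt{\mathfrak{c}})+\delta^2\,\E\big[\big(f(\psi)-\wt f(\wt\psi)\big)\big(K^R*\wt f(\wt\psi)+\check K^R*f(\psi)\big)\big].
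\end{align*}
\end{definition}

The number $\mathfrak{v}$ will turn out to be the relative velocity of the two models. The three expectations that contain a convolution are $O(1)$. For $K^e$ this is clear. For the others, $K_r$ has integral zero, so \eqref{geb} and Lemma \ref{l:gauss}(iii) give the bound $O(\int_0^{R^2}r^{-1/2}\la r\ra^{-1/2}\dd r)$.

Finally, Assumption \ref{a:F} lets us choose $\mathsf{K}\leq\log(1/\e)$ with $\mathsf{K}^2/\log(1/\e)\to\infty$ and $\|\bF\|_{\mathcal{C}^\alpha[-3\mathsf{K},3\mathsf{K}]}\leq\e^{-o(1)}$.

\begin{prop}\label{p:step}
Take two models with $|\mathfrak{v}|\leq\e^{5/4}$. There is a deterministic continuous function $\mathfrak{a}$ on $[0,T]$ such that, for every admissible $h_0$, the two solutions started from $h_0$ satisfy
\begin{align*}
\sup_{[0,T]\times\Sp}|h(t,x)-\wt h(t,x)-\mathfrak{a}(t)|\lesssim\delta^{-1}\e^{\lambda/2}.
\end{align*}
Moreover, $|\grad h|$ and $|\grad\wt h|$ are at most $\mathsf{K}$ on $[0,T]\times\Sp$ w.o.p.
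\end{prop}

\subsection{Construction of the two models}

\begin{lemma}\label{l:models}
There are models $(F,\rho)$, $(\wt F,\wt\rho)$ and a number $c\lesssim\delta^2$ such that $|\mathfrak{v}|\leq\e^{5/4}$ and
\begin{align*}
|F(u)-\bF(u)+\mathbf{a}u|\leq\e^2,\qquad\wt F(u)=\beta u^2+\delta^{-1}cu\qquad\text{for }|u|\leq\mathsf{K}.
\end{align*}
If $\bF$ and $\brho$ are even, then $\mathbf{a}=c=0$.
\end{lemma}

\begin{proof}
Fix an even smooth cutoff equal to $1$ on $[-\mathsf{K},\mathsf{K}]$ and supported in $[-2\mathsf{K},2\mathsf{K}]$. To obtain $F$, convolve $\bF(u)-\mathbf{a}u$ with an even mollifier at scale $\e^3$ and multiply by the cutoff. The error on $[-\mathsf{K},\mathsf{K}]$ is at most $\e^{3\alpha-o(1)}$, and $|f|\leq\e^{-3(1-\alpha)-o(1)}$. This gives the first two bounds in \eqref{model}. The variance of $\psi$ is within $C\delta$ of $\sigma^2$, and the cutoff changes Gaussian expectations by less than any power of $\e$. So Gaussian integration by parts and \eqref{beta} give $\E f(\psi)=O(\delta)$ and $\E f'(\psi)=2\beta+O(\delta)$.

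Let $\wt F_c$ be the cutoff times $\beta u^2+\delta^{-1}cu$, and let $\mathfrak{v}(c)$ be the resulting velocity. For $c\lesssim\delta^2$ this is a model. We have $\mathfrak{v}(0)\lesssim\delta^2$. Since $\wt F_c-\wt F_0$ and its derivative are $O(\delta)$, and the kernels have $L^1$ norm $O(R)$, we also have $\mathfrak{v}(c)=\mathfrak{v}(0)-c+O(\delta^3R)$. Take $c=\mathfrak{v}(0)$.

In the even case $f$ and $\wt f_0$ are odd, and $e,K^R,K^e$ are odd in $x$. Reflecting $\xi$ in space changes the sign of every random variable in the definition of $\mathfrak{v}(0)$. Hence $\mathfrak{v}(0)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}
We first consider \eqref{HQ} on a torus of length $1$ or $\e^{-2}$. Let $\bh^\e$ be any solution and let $\bh_0$ be Lipschitz. The function $H(t,x)=\delta^{-1}\bh^\e(\e^2t,\e(x-\delta\mathbf{a}t))$ solves \eqref{micro} with nonlinearity $\bF(u)-\mathbf{a}u$ and kernel $\rho$, driven by the rescaled and sheared white noise. With the same noise, let
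\begin{align*}
\partial_t\wt H=\Delta\wt H+\delta\beta|\grad\wt H|^2+c\grad\wt H+\wt\rho*\xi,\qquad\wt H(0,x)=\delta^{-1}\bh_0(\e x).
\end{align*}
Put $\mathbf{v}_\e=\e^{-1}(\delta\mathbf{a}+c)$. The noise $\wt\rho*\xi$ is white in time. By It\^o's formula, $\delta\wt H(t,x-ct)$ is therefore a constant times $t$ plus $\wt\bh^\e(\e^2t,\e x)$. Here $\wt\bh^\e$ is the function of Lemma \ref{l:she}, built from the noise of $\bh^{(\e)}$.

Fix a time $S\leq t_+\e^{-2}$ and let $g=P_{1/\e}\wt H((S-1)_+)$. By Lemma \ref{l:she}(i), $g$ is admissible w.o.p., and $|g-\wt H(S)|\lesssim\e^{-1/4}$. Both kernels are supported in times $[0,1]$, so $g$ is independent of both smoothed noises after time $S$. We can thus apply Proposition \ref{p:step}, conditionally on $g$, to the two models of Lemma \ref{l:models} started from $g$ at time $S$.

The gradients of these two solutions stay below $\mathsf{K}$. So the second is a classical solution of the equation for $\wt H$, and the first is a classical solution of the equation for $H$ up to an error $\delta\e^2$. Comparing a viscosity solution with a strict classical sub- or supersolution requires no regularity of the nonlinearity. We conclude that w.o.p., for all $A\in\R$ and $r\in[0,T]$,
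\begin{align}
\|H(S+r)-\wt H(S+r)-A-\mathfrak{a}(r)\|_\infty\leq\|H(S)-\wt H(S)-A\|_\infty+\mathcal{E},\label{restart}
\end{align}
where $\mathcal{E}=\Lambda^C\delta^{-1}\e^{\lambda/2}$.

We next show that $\mathfrak{a}$ is nearly linear. The bound \eqref{restart} also holds if $H$ is replaced by the solution of the model $(F,\rho)$ started from $\wt H(0)$. For $r+r'\leq T$, apply it once on $[0,r+r']$, and then successively on $[0,r]$ and $[r,r+r']$. Since $\mathfrak{a}$ is deterministic, we get
\begin{align*}
|\mathfrak{a}(r+r')-\mathfrak{a}(r)-\mathfrak{a}(r')|\leq3\mathcal{E}.
\end{align*}
The function $\mathfrak{a}(r)-r\mathfrak{a}(T)/T$ has the same property and vanishes at $T$. Take a point $r$ where its modulus is largest, and double whichever of $r$ and $T-r$ is smaller. This shows that the modulus is at most $9\mathcal{E}$.

Now iterate \eqref{restart} over $O(\tau^{-1})$ consecutive intervals. We find that $H-\wt H-t\mathfrak{a}(T)/T$ is bounded by its initial supremum plus $O(\tau^{-1}\mathcal{E})$. Multiply by $\delta$ and use Lemma \ref{l:she}(i) again. For a constant $\mathbf{C}_\e$ that does not depend on the data, w.o.p.
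\begin{align}
\sup_{t\leq t_+,\,x}|\bh^\e(t,x-\mathbf{v}_\e t)-\mathbf{C}_\e t-\bh^{(\e)}(t,x)|\leq\|\bh^\e(0)-\bh_0\|_\infty+\e^{\lambda/4}.\label{global}
\end{align}
This proves the theorem on $\T$.

On $\R$, we compare with the torus of length $\e^{-2}$. We periodize the noise, and choose periodic data with the same Lipschitz constant that agree with $\bh_0$ on $|x|\leq\e^{-2}/4$. On $|x|\leq\e^{-2}/5$, the difference of the two solutions of \eqref{HQ} solves a homogeneous linear equation with drift at most $C\e^{-1/2}$. Comparison with barriers of linear growth bounds this difference by $\e^{-C}$ w.o.p. The maximum principle then bounds it by
\begin{align*}
\e^{-C}\exp(C\e^{-1/2}t)\cosh(x)/\cosh(\e^{-2}/5),
\end{align*}
which is negligible for $|x|\leq2\e^{-1}$. Lemma \ref{l:she}(ii) compares the two Cole--Hopf solutions. So the theorem follows from \eqref{global}, with $c_*=\lambda/5$. \qed

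\subsection{Proof of Theorem \ref{t1}}
On $\T$, approximate $\bh_0$ uniformly by Lipschitz functions and use \eqref{global} and Lemma \ref{l:she}(iii). On $\R$, choose Lipschitz functions $\bh_0^{\pm,n}$, bounded by a common multiple of $1+|x|$, that are within $1/n$ of $\bh_0$ on $[-n,n]$ and satisfy $\bh_0^{-,n}\leq\bh^\e(0)\leq\bh_0^{+,n}$ for small $\e$. By the comparison principle, $\bh^\e$ lies between the solutions with these data. Apply Theorem \ref{t2} to both, and let $n\to\infty$ using Lemma \ref{l:she}(iii). The claims about $\mathbf{v}_\e$ follow from Lemma \ref{l:models}. \qed

\section{Proof of Proposition \ref{p:step}}\label{s3}
We collect the notation for this section first.
\begin{itemize}
\item Let $X$ solve \eqref{micro} with $F=0$ and zero data. Put $U=\grad h$ and $b=\delta f(U)$, and define $v$ and $V$ by
\begin{align*}
U=\grad X+P_t\grad h_0+\delta v=\psi+\delta V.
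\end{align*}
Then $v(t)=\int_0^tK_{t-s}*F(U(s))\dd s$, and $\delta V=P_t(\grad h_0-\psi(0))+\delta v$. The first term of $\delta V$ and its gradient are $O(\la t\ra^{-1/4})$, by admissibility and Lemma \ref{l:gauss}(iv).
\item We embed $h_0$ in the admissible family $\theta h_0$, $\theta\in[0,1]$. For $\theta=0$, all laws are invariant under spatial shifts.
\item For $\eta\in L^2(\R\times\Sp)$, both $y=\D_\eta h$ and $y=\partial_\theta h$ solve
\begin{align}
\partial_ty=\Delta y+b\grad y+\rho*\eta.\label{lin}
\end{align}
In the first case $y(0)=0$. In the second, $\eta=0$ and $y(0)=h_0$. By \eqref{rho}, each spatial derivative of $(\rho*\eta)(s)$ has $L^2(\Sp)$ norm at most $C\bar\eta(s)$, where $\int\bar\eta^2\leq\|\eta\|^2$.
\end{itemize}
Since $F$ and $b$ are bounded, the maximum principle and heat kernel bounds give crude estimates. The suprema and local H\"older norms of our fields, and the derivatives to which we apply \eqref{poin} and \eqref{meyer}, have all moments at most $\e^{-C}$. We use this in two ways without further comment. By taking a fine net, a bound that holds w.o.p.\ for each point, interval or box holds w.o.p.\ for all of them at once. Also, we can pass between w.o.p.\ bounds and bounds on all moments.

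\subsection{Estimate for $v$}

\begin{lemma}\label{l:apriori}
On $[0,T]\times\Sp$ we have $|v|+|\grad v|+\|\D v\|\lesssim1$. The drift $b$ is $O(\delta)$-regular in the sense of Definition \ref{d:reg}.
\end{lemma}

\begin{proof}
\emph{Step 1: a bound on $b$ in terms of $v$.} Let $t\geq3$. Since $|b|\lesssim\delta$, Duhamel's formula for \eqref{lin} gives the deterministic bound
\begin{align}
|\D_\eta U|+|\D_\eta v|\lesssim\|\eta\|\quad\text{up to time $t$, if $\eta$ is supported in times $[t-3,t]$.}\label{window}
\end{align}
We have $\D_{e_z}U(z)=1+\delta\D_{e_z}v(z)$. The product rule for the divergence, applied to $F(U(z))e_z$, gives the identity
\begin{align}
f(U)=F(U)N-\dv(F(U)e_z)-\delta f(U)\D_{e_z}v.\label{ibp}
\end{align}

Fix an interval $I$ with $1\leq|I|\leq\sqrt T$, and let $A=\int_IF(U(t,x))e_{t,x}\dd x$. This is supported in times $[t-3,t]$. Condition on the noise outside that window. The functions $e_{t,x}$ are bounded and have bounded overlap. So by \eqref{window}, both $\|A\|$ and the Hilbert--Schmidt norm of the derivative of $A$ within the window are $O(|I|^{1/2})$. By \eqref{meyer}, $\dv A\lesssim|I|^{1/2}$.

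Next, $\E[F(\psi)N]=\E f(\psi)$. By \eqref{poin} and Lemma \ref{l:gauss}(ii), $\int_I(F(\psi)N-\E f(\psi))\lesssim|I|^{1/2}$. Finally, $(F(U)-F(\psi))N\lesssim\delta|V|$. Inserting these bounds into \eqref{ibp}, we get
\begin{align}
\int_Ib(t,x)\dd x\lesssim\delta|I|^{1/2}+|I|\big(\delta\la t\ra^{-1/4}+\delta^2\tau^{-1/4}+\delta^2\|v(t)\|_\infty\big).\label{bint}
\end{align}
For $t\leq3$ or $|I|\leq1$ this follows from $|b|\lesssim\delta$. Put $W=\tau^{-1/4}$, and note that $\delta T^{1/4}=\tau^{1/4}$. On the event that \eqref{bint} holds, $b$ is $O(\delta)$-regular for as long as $|v|\leq W$.

\emph{Step 2: a bound on the derivatives of $v$ in terms of $b$.} Suppose that $b$ is $O(\delta)$-regular up to time $t$. We apply Lemma \ref{l:pde} with $\omega=1$ to $p=\grad y$. Data $(\rho*\eta)(s)$ inserted at time $s$ have $\nn{p^0}_{3/4}\lesssim\bar\eta(s)$. The data $h_0$ have $\nn{p^0}_{1/4}\lesssim1$. Hence
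\begin{align}
\D_\eta v(t,x)\lesssim\int_0^t\la t-s\ra^{-1/2}\bar\eta(s)\dd s\lesssim\|\eta\|,\qquad\partial_\theta v(t,x)\lesssim1.\label{Dv}
\end{align}

\emph{Step 3: continuity argument.} Let $Y_t=\min(W,\sup_{[0,t]\times\Sp}|v|)$. Its derivative vanishes almost surely on $\{Y_t=W\}$. On the complement, Steps 1 and 2 apply. So $\|\D Y_t\|\lesssim1$, and $Y_t-\E Y_t\lesssim1$ by \eqref{poin}.

Suppose that $\E Y_t\leq W/2$ for all $\theta$. Then $Y_t<W$ w.o.p., so \eqref{Dv} holds w.o.p.\ up to time $t$. For $\theta=0$ we have $\E v=0$, because $v$ is shift invariant in law and has zero spatial mean. Integrating in $\theta$ and using \eqref{poin}, we get $v\lesssim1$ up to time $t$. In particular, $\E Y_t\leq W/4$ for all $\theta$. The function $t\mapsto\sup_\theta\E Y_t$ is continuous and vanishes at $0$, so it never reaches $W/2$. This proves all claims except the bound on $\grad v$.

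For that, split the integral defining $\grad v$ at $t-s=\e^2$. This gives $\|\grad v\|_\infty\lesssim1+\e\|\grad U\|_\infty\lesssim1+\e\delta\|\grad v\|_\infty$, and the last term can be absorbed.
\end{proof}

It follows that $|U|\leq|\grad X|+2$ w.o.p. The field $\grad X$ is Gaussian with bounded variance, so the last claim of Proposition \ref{p:step} holds.

\subsection{A Boltzmann--Gibbs principle}
In this subsection and the next, $A\lessapprox B$ or $A=O_\mu(B)$ means that $|A|\leq\e^{-C\mu}B$ w.o.p. By Lemma \ref{l:apriori}, $|V|+|\grad V|\lessapprox1$ at times in $[T_0/2,T]$. We use only such times.

Call a kernel $\Gamma$ \emph{short} if it is supported in $|t|\leq R^2$ and
\begin{align*}
|\grad^j\Gamma(t,x)|\leq C|t|^{-1-j/2}\exp(-|x|/\sqrt{|t|}),\qquad j=0,1.
\end{align*}
The kernels $K^R$, $\check K^R$ and $K^e$ are short.

\begin{lemma}\label{l:lln}
For $i=1,2$, let $U_i=\psi_i+\delta V_i$, where $\psi_i\in\{\psi,\wt\psi\}$ and $|V_i|+|\grad V_i|\lessapprox1$. Let $g_i$ be deterministic, with $|g_i|\leq\Lambda$ and $|g_i'|\leq\e^{-10}$. Let $n\in\{1,N\}$, and let $\Gamma$ be short. At any fixed time, for intervals $I$ of length $l\in[1,\e^{-1}]$,
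\begin{align}
\Av_I\big(n\,g_1(U_1)\big)&=\E[n\,g_1(\psi_1)]+O_\mu(l^{-1/8}),\label{lln1}\\
\Av_I\big(n\,g_1(U_1)\,\Gamma*g_2(U_2)\big)&=\E[n\,g_1(\psi_1)\,\Gamma*g_2(\psi_2)]+O_\mu(Rl^{-1/8}).\label{lln2}
\end{align}
\end{lemma}

\begin{proof}
Put $\zeta=l^{-1/8}$, so that $\delta\leq\zeta^3$, and drop the index $i$ for the moment. Let $\mathcal{G}'=g$, and let $g^\zeta,\mathcal{G}^\zeta$ be the mollifications at scale $\zeta^3$. Then $Z=\mathcal{G}(U)-\mathcal{G}^\zeta(\psi)$ satisfies $Z\lessapprox\zeta^3$ and
\begin{align*}
(g(U)-g^\zeta(\psi))\grad\psi=\grad Z-\delta g(U)\grad V.
\end{align*}
Take a smooth $\chi$ with $\mathbf{1}_{[-1,1]}\leq\chi\leq\mathbf{1}_{[-2,2]}$, and put $j(u)=(1-\chi(u/\zeta))/u$. Then $|j|\leq\zeta^{-1}$ and $|j'|\leq C\zeta^{-2}$. Multiplying the last display by $j(\grad\psi)$ gives
\begin{align}
g(U)-g^\zeta(\psi)=E_0+\grad E_1,\qquad E_1=j(\grad\psi)Z\lessapprox\zeta^2,\qquad E_0\lessapprox\chi(\grad\psi/\zeta)+\zeta.\label{E01}
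\end{align}
By Lemma \ref{l:gauss}(i), $\chi(\grad\psi/\zeta)$ has mean $O(\zeta)$. By \eqref{poin} and Lemma \ref{l:gauss}(ii), its average over $I$ fluctuates by $O(\zeta^{-1}l^{-1/2})$. So $\Av_I|E_0|\lessapprox\zeta$. Integrating by parts, for every random function $Y$ we get
\begin{align}
\Av_I\big(Y(g(U)-g^\zeta(\psi))\big)\lessapprox\zeta\sup_I(|Y|+|\grad Y|).\label{replace}
\end{align}

We prove \eqref{lln2}; the proof of \eqref{lln1} is the same without the last factor. The function $Y=n\,\Gamma*g_2(U_2)$ satisfies $|Y|+|\grad Y|\lessapprox R$. To see the gradient bound, put the derivative on $\Gamma$ for time lags above $\e^{40}$, which costs a logarithm, and on $g_2(U_2)$ for smaller lags. By \eqref{replace}, we may replace $g_1(U_1)$ by $g_1^\zeta(\psi_1)$ with error $O_\mu(R\zeta)$. Next,
\begin{align*}
\Av_I\big|\Gamma*(g_2(U_2)-g_2^\zeta(\psi_2))\big|\lessapprox R\zeta.
\end{align*}
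Indeed, time lags below $\zeta^2$ contribute $O(\zeta)$. For larger lags we use \eqref{E01} and move the derivative onto $\Gamma$.

We are left with the stationary field $n\,g_1^\zeta(\psi_1)\,\Gamma*g_2^\zeta(\psi_2)$. By \eqref{poin}, Lemma \ref{l:gauss}(ii) and Minkowski's inequality, its average over $I$ is within $O(R\zeta^{-3}l^{-1/2})=O(R\zeta)$ of its mean. To identify the mean up to this error, apply what we have proved with $V_1=V_2=0$ and take expectations.
\end{proof}

A \emph{box of size $L$} is the product of a time interval of length $L^2$ and a spatial interval with length in $[L/2,L]$. Put $c_0=10^{-3}$.

\begin{lemma}\label{l:bg}
For boxes $Q\subset[T_0,T]\times\Sp$ of size $L\in[1,\e^{-1}]$,
\begin{align*}
\Av_Q(f(U)-2\beta U)=\mathfrak{c}+O_\mu(L^{-1/2-c_0}).
\end{align*}
\end{lemma}

\begin{proof}
Let $\bar f=\int_0^1f(\psi+s\delta V)\dd s$. By \eqref{ibp},
\begin{gather*}
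f(U)-2\beta U=\E f(\psi)-\dv(F(U)e_z)+B_0+\delta B_1,\\
B_0=F(\psi)N-2\beta\psi-\E f(\psi),\qquad B_1=(\bar fN-2\beta)V-f(U)\D_{e_z}v.
\end{gather*}
We now know that $\|\D U\|\lesssim1$. So \eqref{meyer} and the bounded overlap of the $e_z$ show that the divergence term has average $O(L^{-3/2})$.

\emph{The term $B_0$.} It has mean zero. Writing $\dagger$ for the adjoint of a convolution,
\begin{align*}
\D\Av_QB_0=\Av_Q(F(\psi)e_z)+\rho^\dagger K^\dagger A,\qquad A=|Q|^{-1}\mathbf{1}_Q\,(f(\psi)N-2\beta).
\end{align*}
The first term has norm $O(L^{-3/2})$, and $\rho^\dagger$ is bounded on $L^2$. Let $A^\flat$ be the spatial moving average of $A$ over the length $l=L^{1/2}$. The Fourier multiplier of $K$ is at most $1/|\upsilon|$ at spatial frequency $\upsilon$. Hence $\|K^\dagger(A-A^\flat)\|\leq l\|A\|\lesssim L^{-1}$.

We have $\E[f(\psi)N]=\E f'(\psi)$. So \eqref{model} and \eqref{lln1} give $A^\flat\lessapprox L^{-3}l^{-1/8}$, except within distance $l$ of the two lateral sides of $Q$, where $A^\flat\lesssim L^{-3}$. The energy identity for the heat equation yields
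\begin{align*}
\|K^\dagger A^\flat\|\leq\int\|A^\flat(t)\|_{L^2(\Sp)}\dd t\lessapprox L^{-9/16}.
\end{align*}
By \eqref{poin}, $\Av_QB_0\lessapprox L^{-9/16}$.

\emph{The term $B_1$.} Let $\mathfrak{c}'=\delta^{-1}(\mathfrak{c}-\E f(\psi))$. Both $B_1$ and $\mathfrak{c}'$ are $O_\mu(1)$, which suffices if $L\leq\e^{-1/2}$. For larger $L$ it suffices to show that $\Av_QB_1=\mathfrak{c}'+O_\mu(\e^{c_0})$.

Since $\partial_tV=\Delta V+\grad F(U)$, we have $V=V^>+K^R*F(U)$, where $V^>(t)=P_{R^2}V(t-R^2)$. Differentiating the formula for $v$ and using \eqref{window} gives $\D_{e_z}v(z)=(K^e*f(U))(z)+O(\delta)$. Therefore
\begin{align*}
B_1=(\bar fN-2\beta)V^>+(\bar fN-2\beta)K^R*F(U)-f(U)K^e*f(U)+O(\delta).
\end{align*}
For the first term, note that $V^>\lessapprox1$ and $\grad V^>\lessapprox R^{-1}$. We use \eqref{lln1} on intervals of length about $R^{1/2}$, and find that its average is $O_\mu(R^{-1/16})$. For the other two terms we use \eqref{lln2} on intervals of length about $\e^{-1/2}$. Their average is $\mathfrak{c}'+O_\mu(\e^{1/32})$. This proves the claim, since $R^{-1/16}=\e^{1/512}$.
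\end{proof}

\subsection{Comparison of the linearized equations}\label{s:lin}
We now consider both models, with the same initial data. Define
\begin{align*}
d=(h-X)-(\wt h-\wt X),\qquad b'=\wt b+2\beta\delta\grad d,\qquad\mathfrak{g}=b-b'.
\end{align*}
Then $\grad d=\delta(v-\wt v)\lesssim\delta$, so $b'$ is $O(\delta)$-regular as well. We have
\begin{align*}
\mathfrak{g}=\delta(f(U)-2\beta U)-\delta(\wt f(\wt U)-2\beta\wt U)+2\beta\delta\grad(X-\wt X).
\end{align*}
Put $\mathfrak{c}_1=\delta(\mathfrak{c}-\wt{\mathfrak{c}})$, which is $O_\mu(\delta^2)$. Lemma \ref{l:bg} and Lemma \ref{l:gauss}(v) give
\begin{align}
\Av_Q(\mathfrak{g}-\mathfrak{c}_1)\lessapprox\delta L^{-1/2-c_0}\label{gavg}
\end{align}
for the same boxes as before.

Fix $t\leq T$ and $x_0\in\Sp$, and let $\omega(x)=\exp(-\operatorname{dist}(x,x_0)/\sqrt T)$. Let $q$ solve the adjoint equation $-\partial_sq=\Delta q-\grad(bq)$ on $[0,t]$, with $q(t)=P_{\ell^2}(\cdot-x_0)$. Define $q'$ in the same way from $b'$.

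\begin{lemma}\label{l:q}
Both $q$ and $q'$ satisfy
\begin{align}
q\lesssim\ell^{-1}\omega,\qquad q(z)-q(z')\lesssim\ell^{-3/2}|z-z'|_*^{1/2}\omega(x)\quad\text{for }|x-x'|\leq\sqrt T.\label{qreg}
\end{align}
Moreover, $q-q'\lesssim\e^{1+10\lambda}\omega^{1/2}$. These bounds hold for all $(t,x_0)$ simultaneously.
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:pde} in reversed time with $a=0$. The heat flow of $q(t)$ has $\nn{\cdot}_0\lesssim\ell^{-1}$ and $[\cdot]_\omega\lesssim\ell^{-3/2}$. As $\delta\leq\ell^{-1/2}$, this gives the bound on $q$ and on its spatial increments. Restarting at time $s+r$ gives $q(s)-P_rq(s+r)\lesssim\delta\la r\ra^{1/4}\ell^{-1}\omega$, which controls time increments. This proves \eqref{qreg}.

Let $s\in[T_0,t]$, $x_1\in\Sp$ and $\ell_1=\e^{\mu-1}$. Let $y$ solve $\partial_uy=\Delta y+b'\grad y$ on $[s,t]$ with $y(s)=P_{\ell_1^2}(\cdot-x_1)$, and put $p=\grad y$. The same argument gives $p\lessapprox\e^2$ and $p(z)-p(z')\lessapprox\e^2\delta|z-z'|_*^{1/2}$. Differentiating $\la q(u),y(u)\ra$ in $u$ shows that
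\begin{align}
P_{\ell_1^2}(q-q')(s,x_1)=\int_s^t\!\!\int_\Sp\mathfrak{g}\,qp.\label{duh}
\end{align}
We claim that this is $O_\mu(\e^{1+c_1})$, where $c_1=c_0/256$.

Put $\varpi=\e^3\omega$, so that $qp\lessapprox\varpi$ and $\int_0^T\!\int_\Sp\varpi\leq C$. Since $\mathfrak{g}\lesssim\delta$, any time interval of length $O(R^2)$ contributes $O_\mu(\delta R^2\e^2)$, which is negligible. So we may restrict to $u\in[s+R^2,t-R^2]$, and we may assume that this interval has length $L_*^2\geq R^2$.

\emph{Step 1: local expansion.} Define
\begin{align*}
p^>(u)=P_{R^2}p(u-R^2),\quad q^>(u)=P_{R^2}q(u+R^2),\quad\Phi=\delta K^R*\wt f(\wt U),\quad\Phi^*=\delta\check K^R*f(U).
\end{align*}
Duhamel's formula reads $p=p^>+K^R*(b'p)$ and $q=q^>+\check K^R*(bq)$. We freeze $p$ and $q$ inside the convolutions using their H\"older bounds, and we use $b'=\delta\wt f(\wt U)+O(\delta^2)$. This gives
\begin{align*}
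p=p^>+\Phi p+O_\mu(\delta^2R^2\e^2),\qquad q=q^>+\Phi^*q+O_\mu(\delta^2R^2\e\omega).
\end{align*}
Let $S=q^>p^>$ and $\Theta=\delta(f(U)-\wt f(\wt U))(\Phi+\Phi^*)$. Since $\Phi,\Phi^*\lesssim\delta R$ and $\mathfrak{g}=\delta(f(U)-\wt f(\wt U))+O(\delta^2)$, we obtain
\begin{align}
\mathfrak{g}\,qp=(\mathfrak{c}_1+\Theta)qp+(\mathfrak{g}-\mathfrak{c}_1)S+O_\mu(\delta^3R^2\varpi).\label{expand}
\end{align}
The integral of the last term is negligible.

\emph{Step 2: the first term of \eqref{expand}.} Cut $\Sp$ into intervals of length about $\e^{-1/2}$. By \eqref{lln2} and the definition of $\mathfrak{v}$, the average of $\mathfrak{c}_1+\Theta$ on each is $\mathfrak{v}+O_\mu(\e^{1+1/32})$. On such an interval $qp$ oscillates by $O_\mu(\e^{1/4}\varpi)$, while $\mathfrak{c}_1+\Theta\lessapprox\e R$. As $|\mathfrak{v}|\leq\e^{5/4}$, this term contributes $O_\mu(\e^{1+1/32})$.

\emph{Step 3: the second term of \eqref{expand}.} The H\"older bounds and the equations for $p$ and $q$ give
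\begin{align*}
S\lessapprox\varpi,\qquad S(z)-S(z')\lessapprox\delta|z-z'|_*^{1/2}\varpi,\qquad|\grad S|+|\partial_uS|\lessapprox\delta R^{-1/2}\varpi.
\end{align*}
Partition the strip into boxes of size $L_*$. Subdivide each box into eight boxes of half the size, and repeat until the size is comparable to $R^{1/8}$. Let $S_L$ be the function equal, on each box of size $L$, to the average of $S$ over that box.

By the derivative bound, replacing $S$ by the finest $S_L$ costs $O_\mu(\delta^2R^{-1/4})$. The difference $S_L-S_{2L}$ is constant on boxes of size $L$ and is $O_\mu(\delta L^{1/2}\varpi)$. By \eqref{gavg}, it contributes $O_\mu(\delta^2L^{-c_0})$. Finally, $S_{L_*}$ contributes $O_\mu(\delta L_*^{3/2-c_0}\e^2)$, which is $O_\mu(\e^{1+c_0})$. The sum of all these is $O_\mu(\delta^2R^{-c_0/8})=O_\mu(\e^{1+c_1})$. This proves the claim.

\emph{Step 4: conclusion.} We now fix $\mu\leq10^{-2}$ so small that \eqref{duh} is at most $\e^{1+\mu}$ in absolute value. By \eqref{qreg}, removing $P_{\ell_1^2}$ costs $O(\ell^{-3/2}\ell_1^{1/2})$. For $s<T_0$, moving to the time $\min(T_0,t)$ costs $O(\ell^{-3/2}T_0^{1/4})$. Therefore $q-q'\lesssim\e^{1+\mu/4-3\lambda/2}$ everywhere. Take the geometric mean with the bound $q-q'\lesssim\e^{1-\lambda}\omega$, and recall that $\mu=100\lambda$.

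All estimates above are pathwise consequences of Lemmas \ref{l:apriori}, \ref{l:lln} and \ref{l:bg} and the bound on $X-\wt X$. So they hold for all $(t,x_0)$ on a single event.
\end{proof}

\subsection{Proof of Proposition \ref{p:step}}
Let $[\cdot]$ be the H\"older seminorm of Appendix \ref{sA} with $\omega=1$, and put
\begin{align*}
\mathfrak{d}=\sup_{t\leq T}\big([d(t)]+\|\grad d(t)\|_\infty\big),\qquad Y(t,x)=P_{\ell^2}(h-\wt h)(t,x).
\end{align*}
Since $\grad d\lesssim\delta$, we have $\mathfrak{d}\lesssim1$. The drift $b'-\wt b$ is $O(\delta\mathfrak{d})$-regular.

Differentiate $Y$ in a direction $(\eta,\dot\theta)$ with $\|\eta\|+|\dot\theta|\leq1$. Let $\wt y$ and $y'$ solve \eqref{lin} with source $\wt\rho*\eta$, data $\dot\theta h_0$, and drifts $\wt b$ and $b'$ respectively. By duality, the derivative of $Y(t,x_0)$ is $\mathcal{E}_1+\mathcal{E}_2$, where
\begin{align*}
\mathcal{E}_1&=\int_0^t\big(\la q,\rho*\eta\ra-\la q',\wt\rho*\eta\ra\big)\dd s+\dot\theta\la q(0)-q'(0),h_0\ra,\\
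\mathcal{E}_2&=P_{\ell^2}(y'-\wt y)(t,x_0).
\end{align*}

\emph{The term $\mathcal{E}_1$.} Extend $q$ and $q'$ by zero outside $[0,t]$. Lemma \ref{l:q} gives $\|q-q'\|_{L^2}\lesssim\delta^{-1}\e^{10\lambda}$. By \eqref{rho} and Plancherel's theorem, $\|\rho^\dagger q-q\|_{L^2}$ is bounded by a constant times the largest $L^2$ distance between $q$ and its shifts by at most one in each variable. By \eqref{qreg} this is $O(\e^{-2\lambda})$. The same holds for $\wt\rho$ and $q'$. Finally, $q(0)-q'(0)$ has integral zero, so we may subtract $h_0(x_0)$ from $h_0$. The pairing with $h_0$ is then $O(\e^{1+10\lambda}T^{3/4})$. Altogether,
\begin{align}
\mathcal{E}_1\lesssim\delta^{-1}\e^{10\lambda}.\label{E1}
\end{align}

\emph{The term $\mathcal{E}_2$.} Consider two solutions of the homogeneous equation, with drifts $b'$ and $\wt b$ and the same data, whose gradient has heat flow $p^0$. Let $a\in\{1/4,3/4\}$. In the notation of Appendix \ref{sA}, the difference of the solutions is
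\begin{align*}
\mathcal{I}_{\wt b}(p'-\wt p)+\mathcal{I}_{b'-\wt b}\,p',
\end{align*}
where $p'$ and $\wt p$ are their gradients. Take the gradient, apply Lemma \ref{l:pde}, and absorb the first term. This gives $\nn{p'-\wt p}_{a-1/4}\lesssim\delta\mathfrak{d}\nn{p^0}_a$. Applying the lemma again, the difference after time $u$ has supremum $O(\delta\mathfrak{d}\la u\ra^{3/4-a}\nn{p^0}_a)$. By interpolation, its H\"older seminorm is $O(\delta\mathfrak{d}\la u\ra^{1/2-a}\nn{p^0}_a)$.

We use $a=3/4$ for the source and $a=1/4$ for $h_0$, as in \eqref{Dv}. The Cauchy--Schwarz inequality in time gives
\begin{align}
\|\mathcal{E}_2(t)\|_\infty\lesssim\delta T^{1/2}\mathfrak{d}\leq\delta^{-1}\mathfrak{d},\qquad[\mathcal{E}_2(t)]\lesssim\delta T^{1/4}\mathfrak{d}=\tau^{1/4}\mathfrak{d}.\label{E2}
\end{align}

\emph{Closing the estimate.} For $\ell\leq|x-x'|\leq\sqrt T$, let $\Xi=(Y(t,x)-Y(t,x'))/|x-x'|^{1/2}$. Suppose that $\mathfrak{d}\leq\mathfrak{d}_0$ w.o.p.\ for all $\theta$, where $\mathfrak{d}_0$ is deterministic. By \eqref{E1} and \eqref{E2},
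\begin{align*}
\|\D\Xi\|+|\partial_\theta\Xi|\lesssim\tau^{1/4}\mathfrak{d}_0+\e^{9\lambda}.
\end{align*}
For $\theta=0$ we have $\E\Xi=0$. So \eqref{poin} shows that $\Xi$ obeys the same bound.

The bounds $\grad d\lesssim\delta$ and $X-\wt X\lesssim1$ show that $d-Y$ and $h-\wt h-Y$ are $O(\delta\ell)$. They also show that the H\"older quotients of $d$ at distances below $\ell$ are $O(\delta\ell^{1/2})$. Since $\delta\ell^{1/2}=\e^{\lambda/2}$, we conclude that
\begin{align*}
\mathfrak{d}\lesssim\tau^{1/4}\mathfrak{d}_0+\e^{\lambda/2}.
\end{align*}
The implied factor is the same for every $\mathfrak{d}_0$, and it is at most $\tau^{-1/8}$. A bounded number of iterations therefore gives $\mathfrak{d}\lesssim\e^{\lambda/2}$.

By \eqref{E1} and \eqref{E2}, we now have $\|\D Y\|+|\partial_\theta Y|\lesssim\delta^{-1}\e^{\lambda/2}$. Let $\mathfrak{a}(t)$ be the value of $\E Y(t,x)$ for $\theta=0$. It depends on neither $x$ nor $h_0$. By \eqref{poin}, $Y-\mathfrak{a}\lesssim\delta^{-1}\e^{\lambda/2}$. Since $h-\wt h-Y\lesssim\delta\ell=\delta^{-1}\e^\lambda$, the proof is complete. \qed

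\appendix
\section{PDE estimates}\label{sA}
This section is deterministic. Let $\omega=1$ or $\omega(x)=\exp(-\operatorname{dist}(x,x_0)/\sqrt T)$. We define
\begin{gather*}
\|g\|_\omega=\sup\frac{|g|}\omega,\qquad[g]_\omega=\sup_{0<|x-x'|\leq\sqrt T}\frac{|g(x)-g(x')|}{\omega(x)|x-x'|^{1/2}},\\
\nn{p}_a=\sup_u\la u\ra^a\big(\|p(u)\|_\omega+\la u\ra^{1/4}[p(u)]_\omega\big),\qquad\mathcal{I}_bp(u)=\int_0^uP_{u-r}(bp)(r)\dd r.
\end{gather*}
Time runs over an interval of length at most $T$ and is measured from its start.

\begin{definition}\label{d:reg}
A drift $b$ is \emph{$A$-regular} if $|b|\leq A$ and there is a function $w(t)\geq0$ with $\|w\|_{L^4}\leq A$ such that $|\int_Ib(t,x)\dd x|\leq A|I|^{1/2}+w(t)|I|$ for all $t$ and all intervals with $|I|\leq\sqrt T$.
\end{definition}

This property is preserved by restricting or reversing time.

\begin{lemma}\label{l:pde}
If $b$ is $A$-regular and $a\in[0,3/4]$, then
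\begin{align*}
\|\mathcal{I}_bp(u)\|_\omega\lesssim A\la u\ra^{3/4-a}\nn{p}_a,\qquad\nn{\grad\mathcal{I}_bp}_{a-1/4}\lesssim A\nn{p}_a.
\end{align*}
Suppose also that $A\lesssim\delta$ and $\partial_up=\Delta p+\grad(bp)$. Then, with $p^0(u)=P_up(0)$,
\begin{align*}
\nn{p}_a\leq2\nn{p^0}_a,\qquad\nn{p-p^0}_{a-1/4}\lesssim\delta\nn{p^0}_a.
\end{align*}
\end{lemma}

\begin{proof}
At the cost of doubling $\|w\|_{L^4}$, we may assume that $AT^{-1/4}\leq w\leq A$. At each time, let $b^\flat$ be the moving average of $b$ over the length $L=(A/w)^2$, and put $b^\sharp=b-b^\flat$. Then $|b^\flat|\leq2w$, and $b^\sharp$ has an antiderivative bounded by $2AL^{1/2}$. Considering $|I|\leq L$ and $|I|\geq L$ separately, we get $|\int_Ib^\sharp|\leq4A|I|^{1/2}$ for all $I$.

Let $1\leq|I|\leq\sqrt T$, and let $g$ have H\"older-$\frac12$ seminorm $[g]$ on $I$. Approximate $g$ by step functions on the dyadic subdivisions of $I$, down to unit length. Each level, and the final remainder, contributes at most $CA|I|[g]$. This gives Young's estimate with a logarithmic loss:
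\begin{align*}
\int_Ib^\sharp g\lesssim A\big(|I|^{1/2}\sup_I|g|+|I|[g]\big).
\end{align*}
For $r\geq1$, apply this to $g=p\,\grad^jP_r(x-\cdot)$ on intervals of length $\sqrt r$, and sum using the Gaussian tails, which dominate the variation of $\omega$. For $r\leq1$, use $|b|\leq A$. For $j=0,1,2$ and $r\leq T$ we obtain
\begin{align*}
\|\grad^jP_r(bp)\|_\omega\lesssim r^{-j/2}\Big((A\la r\ra^{-1/4}+w)\|p\|_\omega+A[p]_\omega\Big).
\end{align*}
By interpolation, $[\grad P_r(bp)]_\omega$ obeys the same bound with $r^{-3/4}$ in place of $r^{-j/2}$. The first two claims now follow from
\begin{align*}
\int_0^u(u-r)^{-s}\Big((A\la u-r\ra^{-1/4}+w(r))\la r\ra^{-a}+A\la r\ra^{-a-1/4}\Big)\dd r\lesssim A\la u\ra^{3/4-s-a}
\end{align*}
for $s\in\{0,\frac12,\frac34\}$. For the term with $w$, use $w\leq A$ where $u-r\leq1$ and H\"older's inequality elsewhere. The endpoint cases $s=3/4$ and $a=3/4$ cost only logarithms.

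Finally, $p=p^0+\grad\mathcal{I}_bp$, and $\nn{\grad\mathcal{I}_bp}_a\lesssim\delta T^{1/4}\nn{p}_a=\tau^{1/4}\nn{p}_a$. This term can be absorbed, which gives the last two claims.
\end{proof}

\section{Gaussian estimates}
Let $\dv$ be the adjoint of $\D$, so that $\dv(Ye)=Y\xi(e)-\D_eY$ for deterministic $e$. For $m\geq2$, we use the Gaussian Poincar\'e inequality \cite{P} and Meyer's inequality \cite[Section 1.5]{N}:
\begin{align}
\E|Y-\E Y|^m&\leq C_m\E\|\D Y\|^m,\label{poin}\\
\E|\dv A|^m&\leq C_m\big(\E\|A\|^m+\E\|\D A\|_{\mathrm{HS}}^m\big).\label{meyer}
\end{align}
We also use Gebelein's inequality \cite[Chapter 10]{J}. If $Y_1,Y_2$ are jointly Gaussian vectors, and $r$ is the largest correlation between a linear function of $Y_1$ and one of $Y_2$, then
\begin{align}
|\operatorname{Cov}(g_1(Y_1),g_2(Y_2))|\leq r\,\big(\E g_1(Y_1)^2\,\E g_2(Y_2)^2\big)^{1/2}.\label{geb}
\end{align}

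\begin{lemma}\label{l:gauss}
The following hold uniformly in small $\e$.
\begin{enumerate}[label=(\roman*)]
\item All spatial derivatives of $\psi$ and $N$ have bounded variance. The variances of $\psi$ and $\grad\psi$ are bounded below. For the sheared kernel, $|\E\psi^2-\sigma^2|\leq C\delta$.
\item For $j=0,1$, we have $\|\int\phi(x)\D\grad^j\psi(t,x)\dd x\|\leq C\|\phi\|_{L^2(\Sp)}$. The same holds for $N$.
\item The largest correlation between $(\psi,N)(0)$ and $\psi(t,x)$ is at most $C\la t\ra^{-1/2}$. So is the correlation between $\psi(0)$ and $\wt\psi(t,x)$.
\item The variances of $P_t\psi(0)$ and its gradient are at most $C\la t\ra^{-1/2}$.
\item The variance of $X-\wt X$ is bounded, so $X-\wt X\lesssim1$ on $[0,T]\times\Sp$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $\upsilon$ running over $(2\pi/M)\mathbb{Z}$, we have
\begin{align*}
\E[\psi(t,x)\psi(0)]=\frac1{2M}\sum_{\upsilon\neq0}\mathrm{e}^{i\upsilon x}\iint\mathrm{e}^{-|t-s+s'|\upsilon^2}\widehat\rho_s(\upsilon)\overline{\widehat\rho_{s'}(\upsilon)}\,\nu(\mathrm{d}s)\nu(\mathrm{d}s').
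\end{align*}
The same formula holds for two different kernels. Together with \eqref{rho}, it gives (i)--(iv) for $\psi$. In (i), the shear changes the variance by at most $C\delta$, and replacing the sum by an integral changes it by at most $C/M$. The claims for $N$ hold because $e$ is smooth with compact support and $|k(t,\cdot)|\leq C\la t\ra^{-1}$. The pair $(\psi,N)(0)$ is uniformly nondegenerate, because a fixed part of the variance of $\psi(0)$ comes from outside the support of $e$.

For (v), the $\upsilon$-th mode of $(X-\wt X)(t)$ is a Wiener integral in time. Its kernel is the convolution of $\mathrm{e}^{-s\upsilon^2}\mathbf{1}_{[0,t]}(s)$ with a measure on $[0,1]$. By \eqref{rho}, this measure is the sum of a bounded measure of mass zero and one of total variation at most $C|\upsilon|$. Both parts give kernels of bounded $L^2$ norm. For $|\upsilon|\geq1$ the norm decays rapidly, so we can sum over $\upsilon$.
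\end{proof}

\section{Stochastic heat equation}

\begin{lemma}\label{l:she}
Let $\bh$ solve \eqref{KPZ}. Define $\wt\bh^\e$ in the same way, with $\wt\rho_\e*\xi$ in place of $\xi$ in the stochastic heat equation. Consider times at most $t_++1$.
\begin{enumerate}[label=(\roman*)]
\item On a torus of length between $1$ and $\e^{-2}$, with Lipschitz data, w.o.p.\ we have $|\wt\bh^\e-\bh|\leq\e^{1/5}$, and $|\wt\bh^\e(z)-\wt\bh^\e(z')|\leq\Lambda^{1/2}r^{1/2}$ whenever $z,z'$ are within parabolic distance $r\in[\e,1]$.
\item Suppose that the Lipschitz data and the noises for $\bh$ on $\R$ and on the torus of length $\e^{-2}$ agree on $|x|\leq\e^{-2}/4$. Then w.o.p.\ the two solutions differ by at most $\e$ on $|x|\leq\e^{-1}$.
\item If continuous data converge locally uniformly under a common linear bound, then the solutions $\bh$ converge locally uniformly in probability.
\end{enumerate}
\end{lemma}

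\begin{proof}
For $\beta=0$ these are Gaussian computations, so let $\beta\neq0$. Put $\mathbf{z}^\e=\exp(\beta\wt\bh^\e)$ and $\Omega(x)=\exp(\beta\bh_0(x))$. We use the standard estimates for the mild equation, which follow from the Burkholder and Gronwall inequalities with the weight $\Omega$ \cite{W,BG}. In every $L^m$, uniformly in $\e$ and in the length of the torus, $\mathbf{z}^\e$ and $\mathbf{z}$ are bounded by $C\Omega$. Their increments at parabolic distance $r\leq1$ are bounded by $Cr^{1/2}\Omega$, and $\mathbf{z}^\e-\mathbf{z}$ is bounded by $C\e^{1/4}\Omega$.

We also need all moments of $\Omega/\mathbf{z}^\e$ to be bounded. We recall the argument of Talagrand, used for this equation in \cite{MF}. By the Feynman--Kac formula, $\log\mathbf{z}^\e$ is a convex function of the noise. The same formula bounds $\E\|\D\mathbf{z}^\e\|^2$ by the second moment of the solution with the same data $\Omega$ and coupling $\sqrt2\beta$. Since $\E\mathbf{z}^\e\geq\Omega/C$, the Paley--Zygmund and Markov inequalities show that the event
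\begin{align*}
\mathcal{A}=\{\mathbf{z}^\e\geq\Omega/C',\ \|\D\log\mathbf{z}^\e\|\leq C'\}
\end{align*}
has probability bounded below, for a large constant $C'$. By convexity, $\log(\mathbf{z}^\e/\Omega)\geq-\log C'-C'r$ within Cameron--Martin distance $r$ of $\mathcal{A}$. By the Gaussian isoperimetric inequality, this distance has Gaussian tails. The negative moments follow, and they pass to $\mathbf{z}$ by Fatou's lemma.

Taking logarithms and using Kolmogorov's criterion gives (i). For (ii), apply the same mild estimates to the difference of the two solutions, with the additional weight $\cosh(x)/\cosh(\e^{-2}/4)$. For (iii), use the linearity of the equation, the same estimates with an exponential weight, and the strict positivity of $\mathbf{z}$ \cite{Mu}.
\end{proof}

\end{document}
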